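\documentclass[12pt]{amsart}
\usepackage{a4wide,amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Mat}{\operatorname{Mat}}
\newcommand{\nrd}{\operatorname{nrd}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\rd}{\operatorname{rd}}
\newcommand{\diag}{\operatorname{diag}}

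\begin{document}

\title[Mordell--Weil ranks in unramified towers]
{Nearly linear growth of Mordell--Weil ranks in unramified towers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In a tower of everywhere unramified extensions of a number field, the rank
of an elliptic curve is at most a constant times the degree. We prove that
this bound admits no power saving. For every elliptic curve $E$ over $\Q$
and every $\varepsilon>0$ we construct an infinite unramified solvable tower
$(L_n)$ with $\rank E(L_n)\ge [L_n:\Q]^{1-\varepsilon}$. The same holds for
elliptic curves over a totally real field, provided that the field has odd
degree or the $j$-invariant is not integral. The points are images of CM
points on Shimura curves over totally real fields of growing degree.
\end{abstract}

\maketitle

\section{Introduction}

By the Mordell--Weil theorem, an elliptic curve $E$ has finite rank over every
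number field $L$. The proof bounds this rank in terms of the degree of $L$ and
its discriminant $D_L$. If the root discriminant
$\rd(L)=|D_L|^{1/[L:\Q]}$ stays bounded, the estimate reads
\begin{equation}\label{eq:upper}
\rank E(L)\ll [L:\Q],
\end{equation}
see Proposition \ref{prop:upper}. The root discriminant does not change in
unramified extensions, so \eqref{eq:upper} holds in the infinite class field
towers of Golod and Shafarevich \cite{GS}. The problem considered here is how
fast the rank can really grow in such a tower.

Heegner points give large ranks in several other families of fields. Cornut
\cite{Co} and Vatsal \cite{Va} proved a conjecture of Mazur \cite{Ma} which,
under the Heegner hypothesis, implies linear growth in anticyclotomic
$\Z_p$-extensions. They extended this to totally real base fields in \cite{CV}.
Templier \cite{Te} and Hansen \cite{Ha} obtained growth by a small power of the
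discriminant over Hilbert class fields of varying CM fields. In all these
results the totally real base field is fixed, and the root discriminant tends to
infinity.

For unramified towers, Mazur and Rubin \cite[Theorem 2.19]{MR}, following a
suggestion of Boston, showed that Selmer ranks are unbounded in infinite
$p$-class field towers of imaginary quadratic fields, under a parity hypothesis
and mild conditions at $p$. Their method yields rational points only if
Tate--Shafarevich groups are assumed to be finite.

We show unconditionally that the exponent $1$ in \eqref{eq:upper} is best
possible. Let $E$ be an elliptic curve over a totally real field $k$, and assume
that
\begin{equation}\label{eq:hyp}
\text{$[k:\Q]$ is odd, or $j(E)$ is not an algebraic integer.}
\end{equation}
This covers all elliptic curves over $\Q$, with or without complex
multiplication.

\begin{theorem}\label{thm:main}
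Let $E/k$ satisfy \eqref{eq:hyp}, and let $\varepsilon>0$. There is an infinite
tower of number fields $k\subset L_0\subsetneq L_1\subsetneq L_2\subsetneq\cdots$
such that every $L_n/L_0$ is Galois, solvable, and unramified at all places, and
\[
\rank E(L_n)\ge [L_n:\Q]^{1-\varepsilon}\qquad\text{for all $n$.}
\]
\end{theorem}

Thus all the $L_n$ lie in the Hilbert class field tower of $L_0$. If we only ask
for bounded root discriminant, we come within logarithmic factors of
\eqref{eq:upper}.

\begin{theorem}\label{thm:log}
Let $E/k$ satisfy \eqref{eq:hyp}. There are finite extensions $L/k$ of bounded
root discriminant and arbitrarily large degree $\nu=[L:\Q]$ such that
\[
\rank E(L)\gg \frac{\nu}{\log \nu\,\log\log \nu},
\]
with an absolute implied constant.
\end{theorem}

The tower in Theorem \ref{thm:main} depends on $E$ and $\varepsilon$. We make no
claim about a tower given in advance, such as those of \cite{MR}, and we do not
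decide whether exactly linear growth can occur.

Here is an outline of the proof. We let a totally real field $F$ of degree $d$
run through an unramified tower, and parametrize $E$ by a Shimura curve $X$ over
$F$. The CM points on $X$ whose conductor is a \emph{fixed} rational integer are
defined over fields of bounded root discriminant, yet their number is
exponential in $d$. The difficulty is that we have no useful bound for the
degree of the parametrization, and the nonvanishing theorems quoted above are
not uniform in $F$.

What we can control is the genus of $X$, which is at most exponential in $d$. Let
$p$ be a suitable prime which splits completely in $F$, and let $\lambda$ be one
prime above it. The spectral gap of a Hecke operator is also exponential in $d$.
It follows that CM points of a fixed conductor fill out the supersingular
residue discs modulo $\lambda^2$. There are more supersingular points than zeros
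of a regular differential, so some Heegner point has a $\lambda$-adic logarithm
of the smallest possible valuation (Theorem \ref{thm:unit}). We then raise the
conductor at the \emph{other} $d-1$ primes above $p$. The norm relations turn
this one nonvanishing statement into the linear independence of a whole orbit
under a large $p$-group (Theorem \ref{thm:indep}).

Several ingredients are well known. Congruences between CM points are described
by a definite quaternion algebra, as in the work of Gross and Zagier on singular
moduli \cite{GZ} and its extensions \cite{Zh}, \cite{YZZ}. The use of
equidistribution among supersingular points to prove nontriviality is due to
Cornut and Vatsal, and propagation through norm relations goes back to
\cite{Ma}. Counting the zeros of a reduced differential is Coleman's device
\cite{Col}. For $p$-adic logarithms of Heegner points see \cite{BDP}, and for
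their nonvanishing modulo $p$ on a fixed curve, by a different method, see
\cite{Bu}.

Section \ref{sect:2} introduces the Shimura curves and their CM points, and
Section \ref{sect:3} studies the reduction of these points. Section \ref{sect:4}
contains the independence theorem over a single field $F$, with explicit
constants. In Section \ref{sect:5} we vary $F$ and deduce Theorems
\ref{thm:main} and \ref{thm:log}. Section \ref{sect:6} works out the case of the
curve $X_0(11)$.

\section{Quaternion algebras and Shimura curves}\label{sect:2}

The following data are fixed in Sections \ref{sect:2}--\ref{sect:4}. A hat denotes
the tensor product with $\hat\Z$.

Let $F$ be a totally real field of degree $d\ge2$. Let $B$ be a quaternion algebra
over $F$ which is split at exactly one real place $\tau$ and ramified at no more
than one finite prime. Let $K\subset B$ be a totally imaginary quadratic extension
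of $F$, and let $\OO_B$ be a maximal order containing $\OO_K$. Let $N\ge3$ be an
integer divisible by the reduced discriminant of $B$, and put
\[
U=\hat F^\times\cdot\{u\in\hat\OO_B^\times;\ u\equiv1 \bmod N\}.
\]
Finally, let $E$ be an elliptic curve over $F$, and let $p\ge5$ and $r$ be distinct
primes not dividing $N$. We assume:
\begin{enumerate}
\item[(A1)] $E$ is modular, and its automorphic representation has a
Jacquet--Langlands transfer to $B^\times$ with a nonzero $U$-invariant vector. In
particular, $E$ has good reduction outside $N$.
\item[(A2)] $p$ and $r$ split completely in $F$.
\item[(A3)] Every prime $\fp\mid p$ of $F$ is inert in $K$, and the trace of Frobenius
of $E$ satisfies $a_\fp\not\equiv0,\pm1\pmod p$.
\item[(A4)] $K/F$ is ramified at some finite prime not dividing $N$.
\end{enumerate}
At the primes above $p$ and $r$ we identify the completions of $\OO_B$ with
$\Mat_2(\Z_p)$ and $\Mat_2(\Z_r)$.

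Let $X$ be the Shimura curve over $F$ whose complex points at $\tau$ are
\[
X(\C)=B^\times\backslash(\HH^\pm\times\hat B^\times)/U .
\]
It is smooth and projective. Its geometric components $X_c$ are indexed by the finite
group
\[
\calC=F_+^\times\backslash\hat F^\times/\nrd(U),
\]
where $F_+^\times$ is the group of totally positive elements. For $z\in\HH^+$, the
point $[z,b]$ lies on the component indexed by $\nrd(b)$. We write $g_c$ for the genus
of $X_c$.

\begin{lemma}\label{lem:neat}
Let $B_1$ be a quaternion algebra over $F$, identified with $B$ at the primes dividing
$N$. Suppose that $\gamma\in B_1^\times$ has finite order modulo $F^\times$ and lies in a
conjugate of $U$ at these primes. Then $\gamma\in F^\times$.
\end{lemma}

\begin{proof}
Conjugation by $\gamma$ is an automorphism of $B_1$ of finite order. At each prime
dividing $N$ it preserves a lattice and acts trivially on it modulo $N$. So for each
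eigenvalue $\zeta$, the number $(\zeta-1)/N$ is an algebraic integer. All its conjugates
have absolute value at most $2/3$, hence $\zeta=1$, and $\gamma$ is central.
\end{proof}

\begin{lemma}\label{lem:genus}
For all $c\in\calC$ we have $0<2g_c-2\le D_F^{3/2}N^{5d}$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:neat}, $X_c$ is the quotient of $\HH^+$ by a torsion-free cocompact
Fuchsian group. So $2g_c-2$ is its area divided by $2\pi$. This group contains the image
of the principal congruence subgroup of level $N$ in the norm one group of a maximal
order, a subgroup of index at most $N^{4d}$. By Shimizu's formula
\cite[Chapter 39]{Vo}, the coarea of the norm one group, divided by $2\pi$, is
\[
\frac{4D_F^{3/2}\zeta_F(2)}{(2\pi)^{2d}}
\prod_{\fq\mid\operatorname{disc}B}(\operatorname{N}\fq-1)
\le\frac{4}{24^d}\,D_F^{3/2}N^d.\qedhere
\]
\end{proof}

\subsection{CM points}

Let $z\in\HH^+$ be the fixed point of $K^\times$, and put $x(b)=[z,b]$ for
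$b\in\hat B^\times$. By Shimura's reciprocity law these points are defined over
$K^{\mathrm{ab}}$. With a suitable normalization of the Artin map, $t\in\hat K^\times$ acts
by $x(b)\mapsto x(tb)$.

For a nonzero ideal $\ff\subset\OO_F$ let $\OO_\ff=\OO_F+\ff\OO_K$. The ring class field
$K[\ff]$ is the abelian extension of $K$ with
\[
\Gal(K[\ff]/K)=\hat K^\times/K^\times\hat F^\times\hat\OO_\ff^\times .
\]
Thus $x(b)$ is defined over $K[\ff]$ whenever $b^{-1}\hat\OO_\ff^\times b\subset U$.

\begin{lemma}\label{lem:comp}
Every class in $\calC$ has the form $\nrd(t)$, where $t\in\hat K^\times$ has trivial
components above $p$.
\end{lemma}

\begin{proof}
By class field theory, $F_+^\times\nrd(\hat K^\times)$ is the kernel in $\hat F^\times$ of the
quadratic character of $K/F$. By (A4), this character is nontrivial on $\nrd(U)$. So
$\hat K^\times$ maps onto $\calC$. The components above $p$ can be dropped, because
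$K_\fp^\times=\Q_p^\times\OO_{K,\fp}^\times\subset U$ for $\fp\mid p$.
\end{proof}

\subsection{The modular parametrization}

Let $J=\operatorname{Pic}^0(X/F)$. It is an abelian variety over $F$, geometrically the
product of the Jacobians of the $X_c$, and it has good reduction outside $N$. By (A1),
the Eichler--Shimura relation \cite{Ca}, and Faltings' isogeny theorem, there is a
surjective homomorphism
\[
\psi:J\longrightarrow E
\]
over $F$. Our hypotheses and the Galois module $E(\bar F)\otimes\Q$ depend only on the
isogeny class of $E$. We therefore assume that $\ker\psi$ is connected.

For $\fp\mid p$, the Hecke operator $T_\fp$ reduces to the sum of Frobenius and
Verschiebung, since $U$ contains the center. Consequently
\begin{equation}\label{eq:hecke}
\psi\circ T_\fp=a_\fp\psi .
\end{equation}

\section{Supersingular reduction of CM points}\label{sect:3}

Fix a prime $\lambda\mid p$ of $F$. Then $F_\lambda=\Q_p$, and $M=K_\lambda$ is its unramified
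quadratic extension. Let $W$ be the ring of integers of $M$. We fix an embedding of
$K^{\mathrm{ab}}$ into $\bar M$ over $K$. Since $M^\times=\Q_p^\times W^\times$, we have
$K[\ff]\subset M$ if $\lambda\nmid\ff$, and $x(b)\in X(M)$ if $b_\lambda=1$. By Lemma
\ref{lem:comp}, every $X_c$ has a point over $M$, and so it is defined over $M$.

\subsection{Congruences between CM points}

Let $B'$ be the totally definite quaternion algebra obtained from $B$ by changing the
invariants at $\tau$ and $\lambda$. Let $\mathcal R\supset W$ be the maximal order of the
division algebra $B'_\lambda$. A superscript $\lambda$ means that the component at $\lambda$ is
omitted. Given an isomorphism $\hat B^\lambda\cong\hat B'^{\,\lambda}$, we define for $m\ge1$
\[
V_m=\Q_p^\times(W+p^{m-1}\mathcal R)^\times,\qquad
Y_m=B'^\times\backslash\hat B'^\times/U^\lambda V_m .
\]
The reduced norm maps the finite set $Y_m$ onto $\calC$. We write $Y_{m,c}$ for the fiber over
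$c$. The stabilizers in $B'^\times/F^\times$ of the points of $\hat B'^\times/U^\lambda V_m$ are
finite, hence trivial by Lemma \ref{lem:neat}. We need the following known facts.

\begin{proposition}\label{prop:red}
Each $X_c$ has a smooth projective model $\calX_c$ over $W$. The isomorphism
$\hat B^\lambda\cong\hat B'^{\,\lambda}$ can be chosen so that the following holds.
\begin{enumerate}
\item[(i)] For $b,b'\in(\hat B^\lambda)^\times$, the points $x(b)$ and $x(b')$ are congruent
modulo $p^m$ if and only if $b$ and $b'$ have the same image in $Y_m$.
\item[(ii)] Reduction identifies $Y_{1,c}$ with the set of supersingular points on the
special fiber of $\calX_c$, and $\#Y_{1,c}=(p-1)(g_c-1)$.
\end{enumerate}
\end{proposition}

\begin{proof}
For sufficiently small compact level away from $\lambda$, Carayol \cite{Ca} constructs a
smooth model. Our model is its quotient by a finite group, which is again a smooth curve
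\cite[Notes on Chapters 8 and 10]{KM}. Over the Witt vectors of $\bar\F_p$, the completion
along the supersingular locus is
\[
B'^\times\backslash\big(\mathcal D\times\Z/2\Z\times(\hat B^\lambda)^\times\big)/U^\lambda .
\]
Here $\mathcal D$ is the deformation space of the one-dimensional formal group of height
$2$, and $B'^\times$ acts on $\Z/2\Z$ through the valuation of the reduced norm at $\lambda$.
The point $x(b)$ is the class of $(\xi,0,b)$, where $\xi$ is the canonical lift with
endomorphism ring $W$. This is the description in \cite[Section 11]{Ca} and
\cite[Section 8.2]{YZZ}, divided by the center; see also \cite[Section 5]{Zh}.

As the stabilizers are trivial, each residue disc is a copy of $\mathcal D$. By Gross
\cite{Gr}, the endomorphism ring of $\xi$ modulo $p^m$ is $W+p^{m-1}\mathcal R$. So an element
of $\mathcal R^\times$ fixes $\xi$ modulo $p^m$ exactly when it lies in $V_m$. This gives (i) and
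the first part of (ii). The number of supersingular points is obtained by comparing
Eichler's mass formula for $B'$ with Shimizu's formula for $B$; see \cite{Ih} and
\cite[Chapters 26 and 39]{Vo}.
\end{proof}

Since $[V_1:V_2]=p^2$, every fiber of $Y_2\to Y_1$ has $p^2$ elements. By Lemma
\ref{lem:genus} and $d\ge2$ we find
\begin{equation}\label{eq:size}
\#Y_{2,c}=p^2(p-1)(g_c-1)\le\big(p^2N^5\rd(F)^{3/2}\big)^d .
\end{equation}

\subsection{Hecke orbits}

Fix an even integer $e>0$ such that
\begin{equation}\label{eq:e}
r^{e/2}>(e+1)\,p^2N^5\rd(F)^{3/2}.
\end{equation}
This condition involves $F$ only through its root discriminant. Put
\[
R=\prod_{\fr\mid r}\GL_2(\Z_r)\diag(r^e,1)\GL_2(\Z_r)\subset(\hat B^\lambda)^\times ,
\]
where the product runs over the $d$ primes of $F$ above $r$.

\begin{proposition}\label{prop:cover}
Let $t\in(\hat B^\lambda)^\times$, and let $c\in\calC$ be the class of $\nrd(t)$. Then $tR$ maps
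onto $Y_{2,c}$.
\end{proposition}

\begin{proof}
Consider $L^2(Y_2)$ with the counting measure. As the stabilizers are trivial, this measure
comes from a Haar measure. Let $(Af)(y)$ be the average of $f(yb)$ over $b\in R$. Since $e$ is
even, we have $\nrd(R)\subset\nrd(U)$. Hence $A$ fixes the functions which factor through
$\calC$.

These functions make up the contribution of the one-dimensional automorphic
representations of $B'^\times$. By the Jacquet--Langlands correspondence, their orthogonal
complement $L_0^2$ comes from Hilbert cusp forms of parallel weight $2$. Such forms are
tempered at all primes \cite{Bl}. A tempered spherical function on
$\operatorname{PGL}_2(\Q_r)$ has absolute value at most $(e+1)r^{-e/2}$ at $\diag(r^e,1)$. So the
norm of the self-adjoint operator $A$ on $L_0^2$ is at most
\[
\theta=\big((e+1)r^{-e/2}\big)^d .
\]
By \eqref{eq:size} and \eqref{eq:e} we have $\theta<1/\#Y_{2,c}$.

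Now let $y\in Y_{2,c}$. Its characteristic function decomposes as
\[
\mathbf 1_y=\frac{1}{\#Y_{2,c}}\mathbf 1_{Y_{2,c}}+f_0,\qquad f_0\in L_0^2,\quad\|f_0\|\le1 .
\]
Therefore $(A\mathbf 1_y)(t)\ge1/\#Y_{2,c}-\theta>0$, which means that $y$ lies in the image
of $tR$.
\end{proof}

\section{CM values of the $p$-adic logarithm}\label{sect:4}

Let $\omega$ be a N\'eron differential of $E$ over $F_\lambda$, and let $\log:E(M)\to M$ be the
associated logarithm. It is a homomorphism which maps the kernel of reduction onto $pW$. The
index of this kernel is $\#E(\F_{p^2})=(p+1)^2-a_\lambda^2$, which is prime to $p$ by (A3). So we
have a homomorphism
\[
\ell=p^{-1}\log:E(M)\longrightarrow W .
\]

\begin{theorem}\label{thm:unit}
There are $t\in\hat K^\times$ with trivial components above $p$, and $b,b'\in tR$, such that the
point
\[
P_0=\psi\big(x(b)-x(b')\big)
\]
satisfies $\ell(P_0)\in W^\times$.
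\end{theorem}

\begin{proof}
The kernel of $\psi$ is an abelian variety, $J$ has good reduction at $\lambda$, and the
ramification index of $F_\lambda$ is $1<p-1$. Under these conditions the N\'eron models of
$\ker\psi$, $J$, and $E$ form a short exact sequence, by a theorem of Raynaud
\cite[Section 7.5, Theorem 4]{BLR}. Hence $\psi^*\omega$ is nonzero modulo $p$.

Over $W$, the N\'eron model of $J$ is the product of the Jacobians of the $\calX_c$. So
$\psi^*\omega$ corresponds to a family of regular differentials $\eta_c$ on the curves
$\calX_c$. Choose $c$ such that $\eta_c$ is nonzero modulo $p$, and choose $t$ for this class as in
Lemma \ref{lem:comp}.

The reduction of $\eta_c$ has at most $2g_c-2$ zeros. As $p\ge5$ and $g_c\ge2$, this is less than
$(p-1)(g_c-1)$. By Proposition \ref{prop:red}(ii), there is a supersingular point $s\in Y_{1,c}$
at which the reduction does not vanish. Take two distinct elements of $Y_{2,c}$ above $s$. By
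Proposition \ref{prop:cover} they are represented by elements $b,b'\in tR$. By Proposition
\ref{prop:red}(i), the points $x(b)$ and $x(b')$ reduce to $s$, but they are not congruent modulo
$p^2$.

Let $u$ be a parameter of $\calX_c$ along the section $x(b')$. Then $u_0=u(x(b))$ has valuation
$1$. On the residue disc of $s$ we have $\eta_c=\sum_{i\ge0}\alpha_iu^i\,du$ with $\alpha_i\in W$ and
$\alpha_0\in W^\times$. Integrating term by term, we obtain
\[
\log P_0=\sum_{i\ge0}\frac{\alpha_i}{i+1}u_0^{i+1}\equiv\alpha_0u_0\pmod{p^2}.\qedhere
\]
\end{proof}

We now raise the conductor. Let $I$ be a set of primes of $F$ above $p$ with $\lambda\notin I$, and
let $\fa=\prod_{\fp\in I}\fp^{j_\fp}$ with $j_\fp\ge1$. The group
\[
G_\fa=\prod_{\fp\in I}\OO_{K,\fp}^\times/\OO_{\fa,\fp}^\times
\]
is a product of cyclic groups of orders $(p+1)p^{j_\fp-1}$. It acts on $K[Nr^e\fa]$ through the Artin
map. Let $Z_\fa$ be its Sylow $p$-subgroup.

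\begin{theorem}\label{thm:indep}
Assume {\rm(A1)--(A4)} and \eqref{eq:e}. Then $E(K[Nr^e\fa])\otimes\Q$ contains the regular
representation of $Z_\fa$. In particular,
\[
\rank E(K[Nr^e\fa])\ge\prod_{\fp\in I}p^{j_\fp-1}.
\]
\end{theorem}

\begin{proof}
Take $b$, $b'$, and $P_0$ from Theorem \ref{thm:unit}, and write $\ff=Nr^e\fa$. Let
$h\in\hat B^\times$ have the component $\diag(p^{j_\fp},1)$ at $\fp\in I$ and $1$ elsewhere. The points
$x(bh)$ and $x(b'h)$ lie on the same component of $X$.

At a prime dividing $\ff$, every unit of $\OO_\ff$ is a scalar times an element congruent to $1$
modulo $\ff$. Moreover, $t$ commutes with $\hat\OO_\ff^\times$. So conjugation by $bh$ or $b'h$ takes
$\hat\OO_\ff^\times$ into $U$, and we get a point
\[
P=\psi\big(x(bh)-x(b'h)\big)\in E(K[\ff])\subset E(M).
\]
The elements $b$ and $b'$ have trivial components above $p$. Hence for $\sigma\in G_\fa$,
\[
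\sigma P=\psi\big(x(b\sigma h)-x(b'\sigma h)\big).
\]

Since $\fp$ is inert in $K$, the lattice $\Z_p^2$ is free of rank one over $\OO_{K,\fp}$, and its
primitive vectors are its generators. So the factor of $G_\fa$ at $\fp$ acts simply transitively on
$\mathbb P^1(\Z/p^{j_\fp}\Z)$, that is, on the sphere of radius $j_\fp$ in the tree of
$\operatorname{PGL}_2(\Q_p)$. The operators $S_j$ of summation over the sphere of radius $j$ satisfy
\[
S_1=T_\fp,\qquad S_2=T_\fp^2-(p+1),\qquad S_{j+1}=T_\fp S_j-pS_{j-1}\quad(j\ge2).
\]
By \eqref{eq:hecke} we have $\psi\circ S_j=\beta_{\fp,j}\psi$ with integers $\beta_{\fp,j}$. Here
$\beta_{\fp,1}=a_\fp$, and $\beta_{\fp,j}\equiv a_\fp^{j-2}(a_\fp^2-1)\pmod p$ for $j\ge2$. By (A3), these
integers are prime to $p$. It follows that
\[
\sum_{\sigma\in G_\fa}\ell(\sigma P)=\ell(P_0)\prod_{\fp\in I}\beta_{\fp,j_\fp}\in W^\times .
\]
All terms on the left lie in $W$, so the sum over some coset of $Z_\fa$ is a unit. Replacing $P$ by
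a conjugate, we may assume that $\sum_{\sigma\in Z_\fa}\ell(\sigma P)\in W^\times$.

Let $\chi:Z_\fa\to\bar M^\times$ be a character. Its values are roots of unity of $p$-power order, so
they are congruent to $1$ modulo the maximal ideal. Thus $\sum_{\sigma}\chi(\sigma)\ell(\sigma P)$ is a unit
as well. The factorization of the group determinant gives
\[
\det\big(\ell(\sigma\rho P)\big)_{\sigma,\rho\in Z_\fa}
=\pm\prod_\chi\sum_{\sigma\in Z_\fa}\chi(\sigma)\ell(\sigma P)\ne0 .
\]
A relation $\sum_\rho n_\rho\,\rho P=0$ with $n_\rho\in\Z$ implies
$\sum_\rho n_\rho\,\ell(\sigma\rho P)=0$ for all $\sigma\in Z_\fa$, and therefore all $n_\rho$ vanish.
\end{proof}

\section{Towers of totally real fields}\label{sect:5}

\subsection{Class numbers and the upper bound}

Every ideal class of a number field $L$ contains an integral ideal of norm at most $|D_L|^{1/2}$. So
its class number satisfies
\begin{equation}\label{eq:h}
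h(L)\le|D_L|\,\zeta_L(2)\le\big(2\rd(L)\big)^{[L:\Q]} .
\end{equation}

\begin{proposition}\label{prop:upper}
Let $E$ be an elliptic curve over a number field $k$. For finite extensions $L/k$ of bounded root
discriminant we have $\rank E(L)\ll[L:\Q]$.
\end{proposition}

\begin{proof}
The field $L'=L\cdot k(E[2])$ has bounded root discriminant and degree at most $6[L:\Q]$. Let $\Sigma$ be
the set of places of $L'$ which are infinite, divide $2$, or are bad for $E$. Then
$\#\Sigma\ll[L:\Q]$. The usual $2$-descent gives
$\rank E(L')\le2\,\#\Sigma+2\log_2h(L')$, and we conclude by \eqref{eq:h}.
\end{proof}

\subsection{The base tower}\label{sect:5.2}

We use the following form of the Golod--Shafarevich theorem, see \cite{TV}. Let $C$ be a totally real
field and $\Sigma$ a finite set of finite primes of $C$. Consider the maximal unramified pro-$3$
extension of $C$ in which $\Sigma$ splits completely. It is infinite if the minimal number of generators
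of its Galois group is at least $2+2\sqrt{[C:\Q]+\#\Sigma}$.

\begin{lemma}\label{lem:tower}
Let $S$ be a finite set of rational primes. There are totally real Galois extensions
$C_0\subsetneq C_1\subsetneq\cdots$ of $\Q$ of $3$-power degree such that $C_0$ is cubic, every $C_n/C_0$ is
unramified, and all primes of $S$ split completely in every $C_n$.
\end{lemma}

\begin{proof}
Choose an integer $w$ with $w-1\ge2+2\sqrt{3+3\,\#S}$. By Chebotarev's theorem there are distinct primes
$q_1,\dots,q_w\equiv1\pmod3$ outside $S$ modulo which all elements of $S$ are cubes. Let $\chi_i$ be a
cubic character of conductor $q_i$. Let $C'$ be the field cut out by all the $\chi_i$, and let $C_0$ be the
field cut out by $\chi_1\cdots\chi_w$. Then $S$ splits completely in $C'$, and $C'/C_0$ is unramified with
group $(\Z/3\Z)^{w-1}$.

So the maximal unramified pro-$3$ extension of $C_0$ in which the primes above $S$ split completely is
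infinite. It is Galois over $\Q$, and we exhaust it by finite Galois subfields $C_n$. These are totally
real, since their degrees are odd.
\end{proof}

Now let $E/k$ satisfy \eqref{eq:hyp}. By potential modularity \cite[Appendix]{Ne}, the curve $E$ becomes
modular over a totally real Galois extension of $k$. As in \cite{Ne}, solvable descent shows that it is
modular over the fixed field $k'$ of a Sylow $2$-subgroup. The degree $[k':k]$ is odd. Let $\pi$ be the
automorphic representation of $E/k'$. If $[k':\Q]$ is even, we fix a prime $\fq$ of $k'$ at which $j(E)$ is
not integral. Then $\pi_\fq$ is a twist of the Steinberg representation.

We make the following choices.
\begin{enumerate}
\item[(a)] Let $N\ge3$ be an integer such that $\pi$ has a nonzero vector fixed by the principal congruence
subgroup of level $N$. If $[k':\Q]$ is even, we require the same of the local Jacquet--Langlands transfer of
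$\pi_\fq$. Note that $\fq\mid N$ in this case.
\item[(b)] Let $p$ and $r$ be distinct primes, not dividing $N$, which split completely in $k'(E[5])$. Then
$p\ge11$, and $a_\fp\equiv2\pmod5$ for all primes $\fp\mid p$ of $k'$. As $|a_\fp|\le2\sqrt p<p-1$, it follows that
$a_\fp\not\equiv0,\pm1\pmod p$.
\item[(c)] Apply Lemma \ref{lem:tower} to the set of primes dividing $Npr$. Put $F_n=k'C_n$ and
$d_n=[F_n:\Q]$.
\item[(d)] By weak approximation, choose a totally imaginary quadratic extension $K_0/F_0$ which is inert at
all primes dividing $Np$ and ramified at some other finite prime. Put $K_n=K_0F_n$.
\end{enumerate}

The extensions $F_n/F_0$ and $K_n/K_0$ are unramified. So $\rd(F_n)$ and $\rd(K_n)$ do not depend on $n$, while
$d_n\to\infty$. The extension $F_n/k'$ is Galois of $3$-power degree, and all primes dividing $Npr$ split
completely in it. By solvable base change \cite{La}, the curve $E$ is modular over $F_n$. Its local
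components at the primes dividing $Npr$ are those of $\pi$.

We have $d_n\equiv[k':\Q]\pmod2$. Let $B_n$ be a quaternion algebra over $F_n$ ramified exactly at $d_n-1$ real
places and, if $d_n$ is even, at one prime above $\fq$. By (d), the field $K_n$ embeds into $B_n$. Therefore
(A1)--(A4) hold for $F_n$, $B_n$, $K_n$, with the same $N$, $p$, $r$ for all $n$. We fix one even integer $e$ which
satisfies \eqref{eq:e} for all $F_n$.

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $j\ge2$, and put $f=Nr^ep^j$ and $L_n=K_n[f]$. The norm from $K_{n+1}$ to $K_n$ maps the subgroup defining
$L_{n+1}$ into the subgroup defining $L_n$, so $L_n\subset L_{n+1}$. The subgroup defining $L_n$ is stable under
$\Gal(K_n/K_0)$. Hence $L_n/K_0$ is Galois and solvable.

The extension $L_n/K_0$ is unramified outside $f$. Let $v\mid f$ be a prime of $K_n$. Its inertia group in
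$L_n/K_n$ is a quotient of $(\OO_{K_n,v}/f)^\times$. The order of this group is bounded independently of $n$,
because the primes dividing $f$ split completely in $K_n/K_0$. So the finitely many nontrivial ramification
indices of $L_n/K_0$ are bounded. They are nondecreasing in $n$, hence constant for $n\ge n_0$. It follows that
$L_n/L_{n_0}$ is unramified at all finite places for $n\ge n_0$. All infinite places are complex.

Apply Theorem \ref{thm:indep} with $I$ the set of all primes above $p$ other than $\lambda$, and with
$j_\fp=j$. This gives
\begin{equation}\label{eq:rank}
\rank E(L_n)\ge p^{(j-1)(d_n-1)} .
\end{equation}
On the other hand,
\[
[L_n:\Q]\le2d_n\,h(K_n)\,[\hat\OO_{K_n}^\times:\hat\OO_f^\times]
\le2d_n\,h(K_n)\,(Nr^e)^{2d_n}(2p^j)^{d_n} .
\]
By \eqref{eq:h}, the right-hand side is at most $p^{(j+\kappa)d_n}$, where the constant $\kappa$ depends neither on
$j$ nor on $n$. Consequently
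\[
\liminf_{n\to\infty}\frac{\log\rank E(L_n)}{\log[L_n:\Q]}\ge\frac{j-1}{j+\kappa}.
\]
We choose $j$ so that this exceeds $1-\varepsilon$. Discarding finitely many fields and any repetitions, we
obtain the required tower.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:log}]
Write $d=d_n$. Take one prime $\fp\ne\lambda$ of $F_n$ above $p$, and put $\fa=\fp^{d+1}$ and $\ff=Nr^e\fa$. Then
$Z_\fa$ is cyclic of order $p^d$. By Theorem \ref{thm:indep}, some character $\chi$ of $\Gal(K_n[\ff]/K_n)$ occurs in
$E(K_n[\ff])\otimes\C$ and is faithful on $Z_\fa$. Its order $m$ is at least $p^d$.

Let $L/K_n$ be the cyclic extension of degree $m$ cut out by $\chi$. The representation is defined over $\Q$, so all
$\varphi(m)$ conjugates of $\chi$ occur in $E(L)\otimes\C$. We have $\nu=[L:\Q]=2dm$ and $d\le\log m\le\log\nu$. Hence
\[
\rank E(L)\ge\varphi(m)\gg\frac{m}{\log\log m}\ge\frac{\nu}{2\log\nu\,\log\log\nu}.
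\]
The conductor of every power of $\chi$ divides $\ff\OO_{K_n}$. So the conductor-discriminant formula gives
\[
\rd(L)\le\rd(K_n)\,\operatorname{N}_{F_n/\Q}(\ff)^{1/d}\le\rd(K_0)\,Nr^ep^2 .\qedhere
\]
\end{proof}

\section{An example}\label{sect:6}

Let $E=X_0(11)$ over $k=\Q$. Since $a_7=-2$, we can take $N=11$, $p=7$, and $r=2$. In Lemma \ref{lem:tower} we have
$S=\{2,7,11\}$, and $w=10$ suffices. So let $Q$ be a product of ten distinct primes congruent to $1$ modulo $3$, modulo
each of which $2$, $7$, and $11$ are nonzero cubes. Then $C_0$ is a cyclic cubic field of conductor $Q$, and all fields
$F_n=C_n$ have root discriminant $Q^{2/3}$.

In $\Q(\sqrt{-2})$ the prime $7$ is inert, $11$ splits, and $2$ ramifies. The degrees $d_n$ are odd, so $B_n$ is split at
all finite primes and contains $K_n=C_n(\sqrt{-2})$. Conditions (A1)--(A4) hold, and \eqref{eq:e} becomes
\[
2^{e/2}>(e+1)\cdot7^2\cdot11^5\,Q .
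\]
Put $f=11\cdot2^e\cdot7^j$ and $L_n=K_n[f]$. We have $h(K_n)\le(32\,Q^{4/3})^{d_n}$ by \eqref{eq:h}, and
$[\hat\OO_{K_n}^\times:\hat\OO_f^\times]=(80\cdot2^e\cdot7^{j-1})^{d_n}$. Together with \eqref{eq:rank} this yields
\[
\rank E(L_n)\ge7^{(j-1)(d_n-1)},\qquad
[L_n:\Q]\le\big(5120\cdot2^e\,Q^{4/3}\cdot7^{j-1}\big)^{d_n}.
\]

Here the base of the unramified tower can be named. Let $H$ be the classical ring class field of $\Q(\sqrt{-2})$ of
conductor $f$. It is contained in $L_n$. Let $v\mid f$ be a prime of $K_n$. Its ramification index in $L_n/K_n$ is at most the
order of the image of $\OO_{K_n,v}^\times$ in $\hat\OO_{K_n}^\times/\hat\OO_f^\times$. Since $S$ splits completely in $C_n$, this order is
the same as for $\Q(\sqrt{-2})$. There it equals the ramification index in $H/\Q(\sqrt{-2})$, because the only units are $\pm1$.
Outside $f$, the extension $L_n/K_0$ is unramified. Hence all $L_n$ lie in the Hilbert class field tower of $C_0H$, the
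compositum of a cyclic cubic field and a ring class field of $\Q(\sqrt{-2})$.

\end{document}
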